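\documentclass[leqno]{article}
\usepackage[hmargin=30mm,vmargin=30mm]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[OT2,T1]{fontenc}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\gleg}[2]{\left[\frac{#1}{#2}\right]}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

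\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{cor}[Thm]{Corollary}

\begin{document}
\title{A Tunnell-type formula for congruent number curves over $\QQ[i]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of Tunnell's theorem over the Gaussian field. For every square-free Gaussian integer $\alpha=a+bi$, we express the central $L$-value of $Y^2=X^3-\alpha^2X$ over $\QQ[i]$ through a count of the integer solutions of $x^2+y^2+z^2=a^2+b^2$, weighted by explicit fourth roots of unity. If $\alpha\neq\pm1$ is the area of a right triangle with sides in $\QQ[i]$, then the count is zero. The converse holds if the Tate--Shafarevich group is finite. When the count is not zero, it gives the odd part of the order of that group.
\end{abstract}

\section{Introduction}

Let $K=\QQ[i]$ and $\OO=\ZZ[i]$. This paper concerns the elliptic curves
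\begin{equation}\label{main}
E_\alpha: Y^2=X^3-\alpha^2X,\qquad \alpha\in\OO \text{ square-free},
\end{equation}
which are all the quadratic twists over $K$ of $Y^2=X^3-X$. We call $\alpha$ \emph{congruent over $K$} if there are $A,B,C\in K$ with $A^2+B^2=C^2$ and $AB=2\alpha$. For $\alpha\neq\pm1$, this happens exactly when $E_\alpha(K)$ is infinite.

For a rational integer $\alpha$, Tunnell \cite{T} found a criterion that only involves counting representations by ternary quadratic forms. His proof applies Waldspurger's theorem \cite{W} to holomorphic modular forms of weight $3/2$, and the method extends to totally real fields (see Sirolli and Tornar\'ia \cite{ST}). Waldspurger's formula also holds over $K$, by the work of Chai and Qi \cite{CQ}. However, the metaplectic forms then live on hyperbolic $3$-space, and there are no definite quadratic forms over $K$ from which to build them.

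The finite formulas over imaginary quadratic fields that we know of are in terms of special values of transcendental functions. Those of Birch and Swinnerton-Dyer \cite{BSD} and Zhao \cite{Z} use division values of the Weierstrass function, and that of Ito \cite{I} uses elliptic Dedekind sums. The closest to ours is due to Rosu \cite{Ro}, who expressed the central values of sextic twists over $\QQ[\sqrt{-3}]$ through CM values of a weight $1$ Eisenstein series attached to a second imaginary quadratic field. Our goal is a formula for the whole family \eqref{main} that, like Tunnell's, only involves counting integer points on a quadric.

\bigskip

We first define the count. Write $\alpha=a+bi$ and $m=a^2+b^2$. As $\alpha$ is square-free, $a$ and $b$ are not both even. To a triple $(x,y,z)\in\ZZ^3$ we attach the numbers $d,p,q$ given by:

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
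\hline
type of $\alpha$ & $d$ & $p$ & $q$\\ \hline
I: $a$ odd, $b$ even & $x-b$ & $(a+b-x+y)/4$ & $(a+b-x-y)/4$\\ \hline
II: $a$ even, $b$ odd & $(x-b)/2$ & $(a+y)/4$ & $(a-y)/4$\\ \hline
III: $a$, $b$ odd & $(x+y+a-b)/2$ & $(b-y)/4$ & $(b-x)/2$\\ \hline
\end{tabular}
\end{center}

Let $R(\alpha)$ be the set of solutions of
\begin{equation}\label{sphere}
x^2+y^2+z^2=a^2+b^2,\qquad \gcd(a,b,x,y,z)=1,
\end{equation}
for which $d$ is a positive odd integer and $p,q,z/2$ are integers. For such a solution we put
\begin{equation}\label{eps}
\eps(x,y,z)=\frac{g}{|g|},\qquad g=\sum_{u,v \bmod d}e^{-2\pi i\,(pu^2+\frac z2uv+qv^2)/d}.
\end{equation}
Since $g$ is a quadratic Gauss sum of odd modulus, $\eps$ is a fourth root of unity. The discriminant of the form in the exponent is divisible by $d$ (see \eqref{quadric}). Hence, when $(p,d)=1$, the weight $\eps$ is the Jacobi symbol $\leg{-p}{d}$ for $d\equiv1\,(4)$, and $i\leg{-p}{d}$ for $d\equiv 3\,(4)$.

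The curve $E_\alpha$ depends only on $\pm\alpha$. We choose the sign so that $a\geq0$ in types I and II, and $a+b\geq 0$ in type III, and we define
\[
t(\pm\alpha)=\sum_{(x,y,z)\in R(\pm\alpha)}\eps(x,y,z),\qquad T_\alpha=t(\alpha)-i\,t(-\alpha)\in\OO .
\]
Here the terms of $t(-\alpha)$ are computed with $(-a,-b)$ in place of $(a,b)$. Finally, let $\varpi=\Gamma(1/4)^2/\sqrt{8\pi}=2.62205\ldots$ be the lemniscate constant.

\begin{Thm}\label{thm1}
For every square-free $\alpha\in\OO$ we have
\[
L(E_\alpha/K,1)=\frac{\varpi^2}{2^{e}\sqrt m}\,|T_\alpha|^2,
\]
where $e=4,3,2$ for $\alpha$ of type I, II, III respectively.
\end{Thm}

Together with the theorems of Coates and Wiles \cite{CW} and of Rubin \cite{Ru}, this gives the criterion. As in Tunnell's theorem, one of the two implications is conditional.

\begin{cor}\label{cor1}
Let $\alpha\neq\pm1$ be square-free.
\begin{enumerate}[(i)]
\item If $T_\alpha\neq0$, then $\alpha$ is not congruent over $K$. Moreover $\Sha(E_\alpha/K)$ is finite, and its order is $|T_\alpha|^2$ up to a power of $2$.
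\item If $T_\alpha=0$ and $\Sha(E_\alpha/K)[\ell^\infty]$ is finite for some odd prime $\ell$, then $\alpha$ is congruent over $K$.
\end{enumerate}
\end{cor}

For example, $R(3+i)=\{(3,1,0)\}$ with weight $i$, and $R(-3-i)=\{(1,3,0)\}$ with weight $1$, so that $T_{3+i}=0$. Indeed $3+i$ is the area of the right triangle with sides $2-2i$, $1+2i$, $1-2i$.

The formula can also be read as a statement about integer points on spheres:

\begin{cor}\label{cor2}
\begin{enumerate}[(i)]
\item For an odd square-free rational integer $n>0$, the sum $T_n$ is a perfect square:
\[
T_n=\Bigl(\#\{2u^2+v^2+32w^2=n\}-\tfrac12\#\{2u^2+v^2+8w^2=n\}\Bigr)^2 .
\]
\item There is $\delta>0$ such that $T_\alpha\ll m^{1/2-\delta}$. For $a$ odd, the number of terms in $T_\alpha$ is $m^{1/2+o(1)}$.
\end{enumerate}
\end{cor}

Theorem \ref{thm1} comes from a more precise result. We have $L(E_\alpha/K,s)=L(s,\psi_\alpha)L(s,\overline{\psi}_\alpha)$ for a Hecke character $\psi_\alpha$ of $K$, and we compute $L(1,\psi_\alpha)$ together with its argument.

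\begin{Thm}\label{thm2}
Let $(\nu,\kappa)=(1,\frac14)$, $(-i,\frac{\sqrt2}4)$, $(1+i,\frac{\sqrt{1+i}}2)$ in types I, II, III respectively. Then
\[
L(1,\psi_\alpha)=\frac{\kappa\varpi}{\sqrt m}\Bigl(\sqrt{\alpha/\nu}\;t(\alpha)+\sqrt{-\alpha/\nu}\;t(-\alpha)\Bigr),
\]
where square roots are computed using arguments in $[-\pi,\pi)$ in type II, and in $[-\frac{3\pi}2,\frac\pi2)$ in types I and III.
\end{Thm}

The proof has three steps, which follow the background material of Section \ref{background}. In Section \ref{L} we write $L(1,\psi_\alpha)$ as a sum of values of the Siegel theta constant of genus $2$. This passes through CM values of a weight $1$ Eisenstein series, as in Rosu's formula \cite{Ro}. In Section \ref{CM} we show that all the points that contribute are equivalent to one diagonal point $Z_0$, which depends only on the type of $\alpha$, and we determine the matrices that carry $Z_0$ to them. A splitting of binary theta values into products of unary ones was used by Rodriguez-Villegas and Zagier \cite{RVZ} for forms and CM points belonging to the same field; here the two fields are in general different. In Section \ref{count} we identify these matrices with the solutions of \eqref{sphere}, and their theta multipliers with the weights \eqref{eps}. The Appendix lists some examples.

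\section{Background}\label{background}

For a $2\times2$ matrix $M$ we write $M^*$ for its adjugate and $M[n]=n^tMn$. An integral symmetric matrix is \emph{even} if its diagonal entries are even.

We factor $\alpha=f\alpha_1$ with $f=\gcd(a,b)$. Then $f$ is odd and square-free, $m_1=\Nm\alpha_1$ is square-free and prime to $f$, and $m=f^2m_1$. As $m_1\equiv1,2\,(4)$, the number $-4m_1$ is a fundamental discriminant. We denote its Kronecker character by $\chi$.

Further, we write $\alpha_1=\eta\alpha_0$ with $\alpha_0\equiv1\,(2)$ and $\eta\in\{1,i,1+i,1-i\}$. We fix an integer $r$ such that
\begin{equation}\label{r}
r\equiv i\ (\alpha_0)\qquad\text{and}\qquad
\begin{cases} r\text{ is odd} & \text{if }\eta=1\ \text{(type I)},\\
r\text{ is even} & \text{if }\eta=i\ \text{(type II)},\\
r\equiv\pm1\ (4) & \text{if }\eta=1\pm i\ \text{(type III)}.\end{cases}
\end{equation}
In all cases $r\equiv i\ (\alpha_1)$, and so $m_1\mid r^2+1$.

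\subsection{Hecke characters}

An ideal of odd norm has exactly two generators of the form $\beta=u+2vi$ with $u,v\in\ZZ$. The Hecke character of $E_1$ is $\psi((\beta))=\leg{-4}{u+2v}\beta$, the generator congruent to $1$ modulo $(1+i)^3$. The Hecke character of $E_\alpha$ is $\psi_\alpha=\psi\gleg{\alpha}{\cdot}$, where $\gleg{\cdot}{\cdot}$ is the quadratic residue symbol of $K$. It is ramified exactly at the primes dividing $2\alpha$, and we extend it by zero to the ideals not prime to $2\alpha$.

\begin{Lem}\label{hecke}
For all nonzero $\beta=u+2vi$ we have $\psi_\alpha((\beta))=\chi(u+2rv)\leg{\Nm\beta}{f}\beta$.
\end{Lem}

{\bf Proof:} Both sides vanish unless $\beta$ is prime to $2\alpha$. In that case, quadratic reciprocity in $\OO$ and its supplements (\cite{Le}, Section 5.1) give
\[
\gleg{\alpha_0}{\beta}=\gleg{\beta}{\alpha_0}=\leg{u+2rv}{\Nm\alpha_0},\quad
\gleg f\beta=\leg{\Nm\beta}f,\quad
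\gleg i\beta=(-1)^v,\quad
\gleg{1\pm i}\beta=\leg{8}{u\pm2v}.
\]
By \eqref{r}, the product $\leg{-4}{u+2v}\gleg\eta\beta$ equals $\leg{-4}{u+2rv}$ for $m_1$ odd and $\leg{-8}{u+2rv}$ for $m_1$ even. Multiplying by $\leg{u+2rv}{\Nm\alpha_0}$ gives $\chi(u+2rv)$ in both cases. \qed

\bigskip

Put $\xi(u+2vi)=\chi(u-2rv)$. Replacing $\beta$ by $\overline\beta$ in the Dirichlet series, we obtain
\begin{equation}\label{Lseries}
L(1+s,\psi_\alpha)=\frac12\sum_{0\neq\beta\in\ZZ+2i\ZZ}\leg{\Nm\beta}f\frac{\xi(\beta)}{\beta|\beta|^{2s}} .
\end{equation}

\subsection{Eisenstein series}

Let $S$ run over the $\SL_2(\ZZ)$-classes of positive definite integral symmetric matrices of determinant $m_1$. The forms $S[n]$ represent the $h$ classes of positive binary quadratic forms of discriminant $-4m_1$. Each has $w$ proper automorphisms, where $w=4$ if $m_1=1$ and $w=2$ otherwise. By Dirichlet's formula,
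\[
\Theta(\tau):=\frac1w\sum_S\sum_{n\in\ZZ^2}e^{\pi i\tau S[n]}=\frac hw+\sum_{N\geq1}\Bigl(\sum_{k\mid N}\chi(k)\Bigr)e^{\pi iN\tau}.
\]
The right side is the Fourier expansion of Hecke's Eisenstein series of weight $1$ (\cite{H}):
\begin{equation}\label{eis}
\Theta(\tau)=\frac{\sqrt{m_1}}{2\pi}\left.\sum_{(k,l)\neq(0,0)}\frac{\chi(l)}{(2m_1k\tau+l)\,|2m_1k\tau+l|^{2s}}\right|_{s=0},
\end{equation}
where the value at $s=0$ is defined by analytic continuation.

\subsection{Properties of $\theta$}

For $Z$ in the Siegel upper half-space $\HH_2$, let $\theta(Z)=\sum_{n\in\ZZ^2}e^{\pi iZ[n]}$. The theta group $\Gamma$ consists of the matrices $\gamma=\mat ABCD\in\Sp_4(\ZZ)$ with $AB^t$ and $CD^t$ even, or equivalently with $A^tC$ and $B^tD$ even. We put $J(\gamma,Z)=\det(CZ+D)$. For $\gamma\in\Gamma$, the quotient of $\theta(\gamma Z)$ by $J(\gamma,Z)^{1/2}\theta(Z)$ is a constant root of unity (\cite{M}, Chapter II, \S5).

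Let $P\subset\Gamma$ be the subgroup defined by $C=0$ and $\det D=1$. It acts by $Z\mapsto gZg^t+V$, with $g\in\SL_2(\ZZ)$ and $V$ even, and it preserves $\theta$. We attach to $\gamma$ the coordinates $(c,d,e_1,e_2,e_3)$ given by
\[
c=\det C,\qquad d=\det D,\qquad D^*C=\mat{e_1}{e_2}{e_2}{e_3}.
\]
They satisfy $e_1e_3-e_2^2=cd$, and
\begin{equation}\label{J}
J(\gamma,\diag(\tau_1,\tau_2))=d+e_1\tau_1+e_3\tau_2+c\tau_1\tau_2 .
\end{equation}

\begin{Lem}\label{plucker}
The coordinates identify $P\backslash\Gamma$ with the set of primitive vectors in $\ZZ^5$ that satisfy $e_1e_3-e_2^2=cd$ and whose set of odd coordinates is one of
\[
\{c\},\quad\{d\},\quad\{e_1\},\quad\{e_3\},\quad\{c,d,e_2\},\quad\{e_1,e_2,e_3\}.
\]
For $d$ odd, this parity condition says exactly that $e_1$ and $e_3$ are even.
\end{Lem}

{\bf Proof:} The rows of $(C\ D)$ span an oriented primitive Lagrangian sublattice of $\ZZ^4$ on which $x_1x_3+x_2x_4$ is even, and this lattice determines $P\gamma$. Every such lattice occurs. Indeed, we may complete $(C\ D)$ to a symplectic matrix, and left multiplication by $\mat 1{B'}01$ changes the diagonal of $AB^t$ by that of $B'$ modulo $2$.

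Oriented primitive sublattices of rank $2$ correspond to primitive integer points on the Pl\"ucker quadric. The Lagrangian condition identifies two of the six Pl\"ucker coordinates up to sign, and the five that remain are ours. Finally, $x_1x_3+x_2x_4$ vanishes on exactly six planes of $\FF_2^4$. These are four coordinate planes and the two planes given by $C=1$, $D=\mat0110$ and by $C=\mat1100$, $D=\mat0011$. They give the six patterns listed. \qed

\bigskip

Expressing the multiplier of $\theta$ as a Gauss sum is classical (compare Stark \cite{St}). We include the proof, since we need the branch of the square root.

\begin{Lem}\label{multiplier}
Let $\gamma\in\Gamma$ have $d$ odd and positive, and let $\eps(\gamma)=g/|g|$, where
\[
g=\sum_{u,v\bmod d}e^{-\pi i(e_1u^2+2e_2uv+e_3v^2)/d}.
\]
Let $Z_0=\diag(\tau_1,\tau_2)$ with $\arg\tau_1=\arg\tau_2=\varphi\in(0,\pi)$. Then $J(\gamma,Z_0)$ has an argument in the open interval $(2\varphi-2\pi,2\varphi)$, and with the corresponding square root
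\[
\theta(\gamma Z_0)=\eps(\gamma)\sqrt{J(\gamma,Z_0)}\;\theta(Z_0).
\]
\end{Lem}

{\bf Proof:} Let $M=D^{-1}C$, and take the branch of $\det(1+MZ)^{1/2}$ on $\HH_2$ that tends to $1$ as $Z\to0$. Then
\[
\theta(\gamma Z)=\eps\sqrt d\,\det(1+MZ)^{1/2}\,\theta(Z)
\]
for a constant $\eps$ of modulus $1$. Let $Z$ be the scalar matrix $iy$, with $y\to0^+$. We have $\gamma Z=BD^{-1}+Z'$, where $-Z'^{-1}=-CD^t+iDD^t/y$. Poisson summation gives $y\,\theta(Z)\to1$ and $y\,\theta(\gamma Z)\to d\mu$, where $\mu$ is the mean value of $e^{\pi i(BD^{-1})[n]}$ on $\ZZ^2/D\ZZ^2$. Hence $\eps=\mu/|\mu|$.

The map $n\mapsto Cn$ is onto $\ZZ^2/D\ZZ^2$, and $C^tBD^{-1}C=A^tC-M$ with $A^tC$ even. Thus $\mu$ is the mean value of $e^{-\pi iM[n]}$, which is $g/d^2$, and $\eps=\eps(\gamma)$.

As $Z_0/\tau_1$ is real and positive definite, the eigenvalues $\lambda_1,\lambda_2$ of $MZ_0/\tau_1$ are real. For $0\leq y\leq1$ we have $\det(1+yMZ_0)=(1+y\lambda_1\tau_1)(1+y\lambda_2\tau_1)$, and the argument of each factor stays in $(\varphi-\pi,\varphi)$. This identifies the branch at $Z_0$. \qed

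\bigskip

From now on $Z_0$ is the point in the table below. The values of $\theta(Z_0)$ follow from the classical evaluations $\vartheta(i)^2=\sqrt2\varpi/\pi$ and $\vartheta(1+i)^2=\varpi/\pi$ of $\vartheta(\tau)=\sum e^{\pi in^2\tau}$, together with $\vartheta(\frac{1+i}2)=\sqrt{1+i}\,\vartheta(1+i)$. The last column follows from \eqref{J}.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
type & $Z_0$ & $\theta(Z_0)$ & $\nu$ & $\alpha_\gamma:=\nu J(\gamma,Z_0)$\\ \hline
I & $\diag(1+i,1+i)$ & $\varpi/\pi$ & $1$ & $d+(1+i)(e_1+e_3)+2ic$\\ \hline
II & $\diag(i,i)$ & $\sqrt2\,\varpi/\pi$ & $-i$ & $e_1+e_3+(c-d)i$\\ \hline
III & $\diag(1+i,\frac{1+i}2)$ & $\sqrt{1+i}\,\varpi/\pi$ & $1+i$ & $(1+i)(d+ic)+2ie_1+ie_3$\\ \hline
\end{tabular}
\end{center}

\section{Computing $L(1,\psi_\alpha)$}\label{L}

Let $\cZ\subset\HH_2$ be the set of points
\begin{equation}\label{Z}
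Z=\frac1f\Bigl(\frac{r+i}{m_1}S+V\Bigr),
\end{equation}
where $S$ is integral, symmetric and positive definite of determinant $m_1$, the matrix $V$ is even, and $U=r+VS^*$ satisfies
\begin{equation}\label{U}
\Tr U\equiv0,\qquad\det U\equiv1\pmod f.
\end{equation}
The point $Z$ determines $S$ and $V$. An element of $P$ conjugates $U$ modulo $f$, so $P$ acts on $\cZ$. We write $P_Z$ for the stabilizer of $Z$. For every $P$-invariant function $F$ on $\cZ$,
\begin{equation}\label{mass}
\sum_{Z\in P\backslash\cZ}\frac{F(Z)}{\#P_Z}=\frac1w\sum_S\sum_{V}F(Z).
\end{equation}
Here $S$ runs over classes, and $V$ over even representatives of the symmetric matrices modulo $f$ that satisfy \eqref{U}. We will evaluate \eqref{mass} for $F=\theta$, beginning with the sum over $V$.

\begin{Lem}\label{local}
Let $\ell$ be a prime dividing $f$, let $\mathbf e$ be a nontrivial additive character of $\FF_\ell$, and let $n\in\FF_\ell^2$. Let $W$ run over the symmetric matrices over $\FF_\ell$ such that $WS^{-1}$ has trace $0$ and determinant $1$. Then
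\[
\sum_W\mathbf e(W[n])=\chi(\ell)\sum_{j\in\FF_\ell}\leg{j^2+1}\ell\mathbf e(jS[n])+\begin{cases}\ell&\text{if }n=0,\\0&\text{if }n\neq0.\end{cases}
\]
\end{Lem}

{\bf Proof:} In a basis where $S=\diag(s_1,s_2)$, the matrices in question are $W=\mat{js_1}kk{-js_2}$ with $k^2=-s_1s_2(j^2+1)$. For each $j$ there are $1+\chi(\ell)\leg{j^2+1}\ell$ of them. If $S[n]\neq0$, we take $n$ as the first basis vector and get the formula. As $\sum_j\leg{j^2+1}\ell=-1$, the total number of matrices is $\ell-\chi(\ell)$, which is the formula for $n=0$.

If $n\neq0$ and $S[n]=0$, then $\chi(\ell)=1$, and $S=\mat0110$ in a basis with first vector $n$. Now $W=\diag(k,-1/k)$ with $k\in\FF_\ell^\times$, and both sides equal $-1$. \qed

\begin{Prop}\label{theta_sum}
$\displaystyle\sum_{Z\in P\backslash\cZ}\frac{\theta(Z)}{\#P_Z}=\frac{\sqrt m}{\pi}L(1,\psi_\alpha)$.
\end{Prop}

{\bf Proof:} We apply Lemma \ref{local} to $W=US=rS+m_1V$ at each prime dividing $f$. The Chinese remainder theorem gives
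\[
\sum_Ve^{\pi iV[n]/f}=\sum_{\substack{f_1f_2=f\\ n\in f_1\ZZ^2}}f_1\chi(f_2)\sum_j\leg{j^2+1}{f_2}e^{\pi i(j-r)S[n]/(fm_1)},
\]
where $j$ runs over representatives modulo $f_2$ chosen with $j\equiv r\ (2m_1)$. We multiply by $e^{\pi i(r+i)S[n]/(fm_1)}$ and sum over $n$ and $S$. By \eqref{mass},
\begin{equation}\label{trace}
\sum_{Z\in P\backslash\cZ}\frac{\theta(Z)}{\#P_Z}=\sum_{f_1f_2=f}f_1\chi(f_2)\sum_j\leg{j^2+1}{f_2}\Theta\Bigl(\frac{f_1(j+i)}{f_2m_1}\Bigr).
\end{equation}
Now insert \eqref{eis} and put $\beta=2kf_1(j+i)+lf_2$. As $4m_1\mid2(j-r)$, we have $\xi(\beta)=\chi(lf_2)$. Hence \eqref{trace} is the value at $s=0$ of
\[
\frac{f\sqrt{m_1}}{2\pi}\sum_{f_1f_2=f}\sum_j\leg{j^2+1}{f_2}\sum_{0\neq\beta\in f_2\ZZ+2f_1(j+i)\ZZ}\frac{\xi(\beta)}{\beta|\beta|^{2s}} .
\]
The lattice in the inner sum has index $f$ in $\ZZ+2i\ZZ$. Its image in $\OO/\ell$ is the line spanned by $1$ if $\ell\mid f_1$, and the line spanned by $j+i$ if $\ell\mid f_2$. So the two outer sums choose one line for each $\ell\mid f$, weighted by the Legendre symbol of the norm of a generator.

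If $\ell\nmid\beta$, then $\beta$ lies on a single line, of weight $\leg{\Nm\beta}\ell$. If $\ell\mid\beta$, it lies on all the lines, and their weights add up to $1+\sum_j\leg{j^2+1}\ell=0$. Thus $\beta$ has total weight $\leg{\Nm\beta}f$, and \eqref{Lseries} gives the result. \qed

\section{CM points}\label{CM}

To a point $Z=X+iY\in\HH_2$ we attach the lattice $\Lambda_Z=\ZZ^2+Z\ZZ^2\subset\CC^2$, the Hermitian form $H(v)=v^tY^{-1}\overline v$, and the quadratic form $\rho(n+Zn')=n^tn' \bmod 2$, which has Arf invariant $0$. The elements $\gamma\in\Gamma$ with $\gamma Z=Z'$ correspond bijectively to the $\CC$-linear isomorphisms between the triples $(\Lambda,H,\rho)$ of $Z$ and of $Z'$. The isomorphism attached to $\gamma$ is the inverse of $(CZ+D)^t$ (\cite{M}, Chapter II, \S\S4--5).

Put $N=Y^{-1}$, $U=XN$ and $Y_1=(1+U^2)Y$. For $n\in\ZZ^2$ we have
\begin{equation}\label{mult_i}
in=Z(Nn)-Un,\qquad iZn=Z(U^tn)-Y_1n .
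\end{equation}
Thus $\Lambda_Z$ is an $\OO$-module exactly when $N$, $U$ and $Y_1$ are integral. In that case $n\mapsto Zn$ induces an isomorphism
\begin{equation}\label{quotient}
\ZZ^2/N\ZZ^2\simeq\Lambda_Z/\OO^2,\qquad\text{with $i$ acting on the left side as }U^t.
\end{equation}
Moreover, $H(v)$ and $\partial(v):=\rho(v)+\rho(iv)$ are then additive modulo $2$. By \eqref{mult_i},
\begin{equation}\label{delta}
H(n)=N[n],\quad\partial(n)\equiv(NU)[n],\qquad H(Zn)=Y_1[n],\quad\partial(Zn)\equiv(UY_1)[n].
\end{equation}

In rank one, the lattice $\OO$ with $H(v)=|v|^2$ carries four quadratic forms $\rho$ refining its symplectic form modulo $2$. They are determined by the pair $(\rho(1),\rho(i))$:
\begin{itemize}
\item The forms $(0,0)$ and $(1,1)$ have $\partial=0$. The first belongs to $\tau=i$, and the second is the only one of Arf invariant $1$.
\item The forms $(0,1)$ and $(1,0)$ have $\partial\equiv H$, and multiplication by $i$ exchanges them. They belong to $\tau=1+i$ and also to $\tau=\frac{1+i}2$.
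\end{itemize}
In particular, in all three types the point $Z_0$, and hence every point of $\Gamma Z_0$, satisfies
\begin{equation}\label{parity}
\partial\equiv rH\pmod2.
\end{equation}
The isometries of $\OO^2$ are the $32$ monomial matrices with unit entries. So the stabilizer $G$ of $Z_0$ in $\Gamma$ has order $32$ in type II, and $J(\cdot,Z_0)$ maps it onto $\OO^\times$. In types I and III it is the group of $8$ signed permutation matrices, and $J(\cdot,Z_0)=\pm1$ on $G$.

\begin{Lem}\label{onto}
Let $Z\in\cZ$. In types I and III we have $Z\in\Gamma Z_0$. In type II, either $Z\in\Gamma Z_0$ or $\theta(Z)=0$.
\end{Lem}

{\bf Proof:} For $Z$ as in \eqref{Z} we compute
\[
N=fS^*,\qquad U=r+VS^*,\qquad fY_1=\frac{r^2+1}{m_1}S+2rV+VS^*V .
\]
The last formula shows that $Y_1$ is integral away from $f$. It is also integral at the primes dividing $f$, since $1+U^2\equiv0\ (f)$ by \eqref{U}. So $\Lambda_Z$ is an $\OO$-module. The matrices
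\[
NU-rN=fS^*VS^*,\qquad f(UY_1-rY_1)=(r^2+1)V+2rVS^*V+VS^*VS^*V
\]
are even, so \eqref{parity} holds for $Z$ by \eqref{delta}.

The imaginary part of the Hermitian form is unimodular on $\Lambda_Z$. As $i\Lambda_Z=\Lambda_Z$, so is its real part. A positive definite unimodular $\ZZ$-lattice of rank $4$ contains a vector of length $1$, and such a vector spans an orthogonal $\OO$-summand. Therefore $(\Lambda_Z,H)\simeq\OO^2$, and $\rho$ is a sum of two of the four forms listed above.

If $r$ is odd, both are isomorphic to $(0,1)$, and $Z\in\Gamma Z_0$. If $r$ is even, the Arf invariant forces them to be both $(0,0)$ or both $(1,1)$. In the first case $Z\in\Gamma Z_0$. In the second case, the transformation law under $\Sp_4(\ZZ)$ makes $\theta(Z)$ a multiple of the square of the odd theta constant of genus $1$, which is zero. \qed

\begin{Lem}\label{which}
Let $\gamma\in\Gamma$. In type II, $\gamma Z_0\in\cZ$ if and only if $\alpha_\gamma\in\alpha\OO^\times$. In types I and III, $\gamma Z_0\in\cZ$ if and only if $\alpha_\gamma=\pm\alpha$.
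\end{Lem}

{\bf Proof:} Let $Z=\gamma Z_0$. We have $\Lambda_{Z_0}=\OO\oplus\nu^{-1}\OO$ and $(CZ_0+D)^t\Lambda_Z=\Lambda_{Z_0}$. Hence the $\OO$-module $\Lambda_Z/\OO^2$ has order ideal $(\alpha_\gamma)$.

Suppose that $Z\in\cZ$. By \eqref{quotient}, this module is $(\ZZ/f)^2\oplus\ZZ^2/S^*\ZZ^2$. On the first summand $i$ acts with trace $0$ and determinant $1$, so this summand is $\OO/f$. The second is cyclic of order $m_1$ and $i$ acts on it as $r$, so it is $\OO/\alpha_1$. Thus $(\alpha_\gamma)=(\alpha)$.

We may therefore assume $(\alpha_\gamma)=(\alpha)$ for the rest of the proof. As $\alpha$ is square-free, $\Lambda_Z/\OO^2\simeq\OO/f\oplus\OO/\alpha_1$. By \eqref{quotient} we get $N=fS^*$ with $S$ integral of determinant $m_1$, and $U$ satisfies \eqref{U}. Also $U^t-r$ kills $\ZZ^2/S^*\ZZ^2$, so $U=r+VS^*$ with $V$ integral. Then $Z=UY+iY$ has the form \eqref{Z}, and in particular $V$ is symmetric. So $Z\in\cZ$ if and only if $V$ is even. From \eqref{delta} and \eqref{parity} we know that
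\begin{equation}\label{Veven}
V[S^*n]\equiv0\pmod2\qquad\text{for all }n\in\ZZ^2.
\end{equation}

In types I and II the matrix $S^*$ is invertible modulo $2$, so $V$ is even. This settles type II. In type I, $\alpha_\gamma$ has odd norm, so $d$ is odd. By Lemma \ref{plucker}, $e_1$ and $e_3$ are then even. Hence $\alpha_\gamma\equiv1\equiv\alpha\ (2)$, and $\alpha_\gamma=\pm\alpha$.

In type III, $S$ has rank $1$ modulo $2$. Then $n\mapsto S[n]$ is a nonzero linear form on $\FF_2^2$, and its kernel is the image of $S^*$. By \eqref{Veven}, the linear form $n\mapsto V[n]$ is either zero or equal to it. Choose $k$ with $S_{kk}$ odd. Then $V$ is even if and only if $V_{kk}$ is even. We have
\[
fm_1Z_{kk}=(r+i)S_{kk}+m_1V_{kk},
\]
so $Z_{kk}$ has valuation $-1$ at $1+i$, and
\begin{equation}\label{ratio}
\re Z_{kk}/\im Z_{kk}\equiv r+2V_{kk}\pmod{4\ZZ_2}.
\end{equation}

We compute this ratio in a second way. Let $\iota\in\Gamma$ be the inversion in the $k$-th variable, so that $J(\iota,Z)=Z_{kk}$. The cocycle relation gives $Z_{kk}=\alpha_{\iota\gamma}/\alpha_\gamma$, and so $\alpha_{\iota\gamma}$ has odd norm. This means that the coordinate $e_3$ of $\iota\gamma$ is odd. By Lemma \ref{plucker} its coordinates $c$ and $d$ are even, so $\alpha_{\iota\gamma}\equiv i\ (2)$.

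Write $\alpha_\gamma=\pm(1+\sigma i)\alpha_0$ with $\sigma\in\{1,-1\}$. Then $Z_{kk}$ is a rational multiple of
\[
\alpha_{\iota\gamma}\overline{\alpha}_\gamma=i(1-\sigma i)(u+2vi)=(\sigma u-2v)+(u+2\sigma v)i
\]
for some integers $u,v$ with $u$ odd. So the ratio in \eqref{ratio} is congruent to $\sigma$ modulo $4$. Hence $V$ is even if and only if $\sigma\equiv r\ (4)$. By \eqref{r}, this says that $1+\sigma i=\eta$, that is, $\alpha_\gamma=\pm\alpha$. \qed

\section{Value as a count}\label{count}

\subsection{Proof of Theorems \ref{thm2} and \ref{thm1}}

Let $\cC$ be the set of cosets $P\gamma\in P\backslash\Gamma$ with $\alpha_\gamma=\pm\alpha$ and with $d$ odd and positive.

\begin{Lem}\label{orbit}
Let $F=\theta$ or $F=1$. Then
\[
\sum_{Z\in P\backslash(\cZ\cap\Gamma Z_0)}\frac{F(Z)}{\#P_Z}=\lambda\sum_{P\gamma\in\cC}F(\gamma Z_0),
\]
where $\lambda=\frac14,\frac14,\frac12$ in types I, II, III respectively.
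\end{Lem}

{\bf Proof:} If $Z=\gamma Z_0$, the double coset $P\gamma G$ consists of $\#G/\#P_Z$ cosets of $P$. So the left side equals $\frac1{\#G}\sum F(\gamma Z_0)$, where the sum is over the cosets described in Lemma \ref{which}. We shrink this range using three operations that preserve $F(\gamma Z_0)$.
\begin{enumerate}[(i)]
\item In type II, right multiplication by an element of $G$ with $J=i$ exchanges the conditions $\alpha_\gamma=\pm\alpha$ and $\alpha_\gamma=\pm i\alpha$. We keep the first, and gain a factor $2$.
\item In types II and III, $\alpha_\gamma=\pm\alpha$ implies that $c-d$ is odd. The group $G$ contains an element with $J=\pm1$ and $A\equiv D\equiv0\ (2)$. In type II we take $Z\mapsto-Z^{-1}$. In type III we apply $\tau\mapsto-1/(\tau-2)$ to the first variable and its inverse to the second, and then exchange the variables. Right multiplication by this element exchanges the parities of $c$ and $d$. We keep $d$ odd, and gain a factor $2$. In type I, $d$ is always odd.
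\item Left multiplication by $\diag(1,-1,1,-1)$ changes the sign of all five coordinates. We keep $d>0$, and gain a factor $2$.
\end{enumerate}
Thus $\lambda=\frac28,\frac8{32},\frac48$ in the three types. \qed

\begin{Lem}\label{bijection}
The cosets in $\cC$ with $\alpha_\gamma=\alpha$ correspond bijectively to $R(\alpha)$, in such a way that $\eps(\gamma)=\eps(x,y,z)$. The same holds for $-\alpha$.
\end{Lem}

{\bf Proof:} By Lemma \ref{plucker}, the cosets with $d$ odd are the primitive vectors $(c,d,2p,e_2,2q)$ with $p,q\in\ZZ$ and $4pq-e_2^2=cd$. The condition $\alpha_\gamma=a+bi$ consists of two linear equations. Their solutions are parametrized by $(x,y,z)$ as in the table of the Introduction, with $e_2=z/2$ and
\[
c=(x-a)/2\ \text{ in type I},\qquad c=d+b\ \text{ in type II},\qquad c=d-a\ \text{ in type III}.
\]
If the vector is integral, then so is $(x,y,z)$. Conversely, $c$ is an integer as soon as $d$ is an odd integer. In each type, expanding gives
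\begin{equation}\label{quadric}
4(4pq-e_2^2-cd)=a^2+b^2-x^2-y^2-z^2 .
\end{equation}
The linear map $(a,b,x,y,z)\mapsto(c,d,2p,e_2,2q)$ is invertible over $\ZZ[\frac12]$, and both vectors have an odd entry. So one is primitive if and only if the other is. Finally, the Gauss sum of Lemma \ref{multiplier} is the one in \eqref{eps}. \qed

\bigskip

By Lemma \ref{onto}, the points of $\cZ$ outside $\Gamma Z_0$ contribute nothing to Proposition \ref{theta_sum}. Applying Lemmas \ref{orbit}, \ref{multiplier} and \ref{bijection} in turn, we get
\[
\frac{\sqrt m}\pi L(1,\psi_\alpha)=\lambda\,\theta(Z_0)\Bigl(\sqrt{\alpha/\nu}\;t(\alpha)+\sqrt{-\alpha/\nu}\;t(-\alpha)\Bigr).
\]
The branch is that of Lemma \ref{multiplier}, with $\varphi=\frac\pi2$ in type II and $\varphi=\frac\pi4$ otherwise. As $\pi\lambda\theta(Z_0)=\kappa\varpi$, this is Theorem \ref{thm2}.

If $a>0$ in types I and II, or $a+b>0$ in type III, then $\sqrt{-\alpha/\nu}=-i\sqrt{\alpha/\nu}$, and the bracket equals $\sqrt{\alpha/\nu}\,T_\alpha$. If $a=0$, respectively $a+b=0$, then one of $\pm\alpha/\nu$ lies on the ray excluded in Lemma \ref{multiplier}. The corresponding sum $t$ is then empty. In all cases the bracket has modulus $|\alpha/\nu|^{1/2}|T_\alpha|$, so
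\[
L(E_\alpha/K,1)=|L(1,\psi_\alpha)|^2=\frac{|\kappa|^2}{|\nu|}\cdot\frac{\varpi^2}{\sqrt m}\,|T_\alpha|^2 .
\]
Since $|\kappa|^2/|\nu|=\frac1{16},\frac18,\frac14$, Theorem \ref{thm1} follows. \qed

\subsection{Proof of the corollaries}

{\bf Proof of Corollary \ref{cor1}:} The usual map $(A,B,C)\mapsto\bigl(\frac{\alpha B}{C-A},\frac{2\alpha^2}{C-A}\bigr)$ identifies right triangles of area $\alpha$ with the points of $E_\alpha(K)$ outside $E_\alpha[2]$. We check that these points have infinite order.

Otherwise $E_\alpha(K)$ would contain a point whose annihilator $\mathfrak a$ is $(1+i)^3$ or an odd prime of $\OO$. Then $\psi_\alpha(\mathfrak p)\equiv1\ (\mathfrak a)$ for almost all primes $\mathfrak p$, while $\psi_\alpha(\mathfrak p)=\pm\psi(\mathfrak p)$. If $\mathfrak a=(1+i)^3$, the character $\gleg\alpha\cdot$ is trivial, so $\alpha=\pm1$. If $\mathfrak a$ is odd, almost all prime elements congruent to $1$ modulo $(1+i)^3$ are $\pm1$ modulo $\mathfrak a$. As $\Nm\mathfrak a\geq5$, this contradicts Dirichlet's theorem for $K$. So $\alpha\neq\pm1$ is congruent over $K$ if and only if $E_\alpha(K)$ is infinite.

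We now use the following facts, from \cite{CW} and \cite[Theorem 11.1]{Ru}.
\begin{itemize}
\item If $L(E_\alpha/K,1)\neq0$, then $E_\alpha(K)$ and $\Sha(E_\alpha/K)$ are finite. Up to a power of $2$, the order of the latter is $(\#E_\alpha(K))^2L(E_\alpha/K,1)/|\Omega|^2$, where $\Omega$ generates the period lattice of a minimal model.
\item If $L(E_\alpha/K,1)=0$, then either $E_\alpha(K)$ is infinite, or $\Sha(E_\alpha/K)[\ell^\infty]$ is infinite for every odd prime $\ell$.
\end{itemize}
The model \eqref{main} is minimal at all odd primes, so $|\Omega|^2=\varpi^2/\sqrt m$ up to a power of $2$. Both parts now follow from Theorem \ref{thm1}. \qed

\bigskip

{\bf Proof of Corollary \ref{cor2}:} For $\alpha=n$ we have $L(s,\psi_n)=L(E_n/\QQ,s)$, and Theorem \ref{thm2} reads $L(E_n/\QQ,1)=\varpi T_n/(4\sqrt n)$. Tunnell's formula \cite{T} is the same identity with the square in (i) in place of $T_n$. This proves (i).

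The conductor of $\psi_\alpha$ has norm $O(m)$. The subconvex bound for Hecke characters of a fixed number field \cite{MV} gives $L(1,\psi_\alpha)\ll m^{1/4-\delta}$, and so $T_\alpha\ll m^{1/2-\delta}$. For $a$ odd we have $\cZ\subset\Gamma Z_0$ by Lemma \ref{onto}. Taking $F=1$ in Lemma \ref{orbit} and in \eqref{mass}, and $n=0$ in Lemma \ref{local}, we get
\[
\#R(\alpha)+\#R(-\alpha)=\frac{h}{\lambda w}\prod_{\ell\mid f}(\ell-\chi(\ell)).
\]
By Siegel's theorem $h=m_1^{1/2+o(1)}$, so this number is $m^{1/2+o(1)}$. \qed

\section{Appendix}

The table lists the sets $R(\pm\alpha)$ for some small $\alpha$. Each solution is followed by its weight, and the signs $\pm$ are independent.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|l|l|c|c|}
\hline
$\alpha$ & $R(\alpha)$ & $R(-\alpha)$ & $T_\alpha$ & $|L(1,\psi_\alpha)|$\\ \hline
$1$ & $(1,0,0):1$ & empty & $1$ & $0.6555$\\ \hline
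$-i$ & $(1,0,0):1$ & empty & $1$ & $0.9270$\\ \hline
$1-2i$ & $(-1,0,\pm2):1$, \ $(1,\pm2,0):i$ & empty & $2+2i$ & $1.2399$\\ \hline
$2+i$ & empty & $(1,\pm2,0):1$ & $-2i$ & $1.2399$\\ \hline
$3$ & $(1,\pm2,\pm2):1$ & empty & $4$ & $1.5138$\\ \hline
$3+i$ & $(3,1,0):i$ & $(1,3,0):1$ & $0$ & $0$\\ \hline
$3+2i$ & $(3,\pm2,0):1$ & $(3,0,\pm2):-1$ & $2+2i$ & $0.9764$\\ \hline
$3+3i$ & empty & $(1,1,\pm4):1$ & $-2i$ & $1.2730$\\ \hline
$5$ & empty & $(3,\pm4,0):i$, \ $(3,0,\pm4):-i$ & $0$ & $0$\\ \hline
\end{tabular}
\end{center}

\end{document}
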